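# Convergence of the many-void expansion and analyticity of the effective conductivity of randomly perforated media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Laplace equation with Neumann conditions on many random voids, which may touch, overlap and have arbitrary shape. For a dilute Poisson cloud, the expansion of the solution in $n$-void interactions converges geometrically in the energy norm, uniformly in the number of voids. The density expansion of the effective conductivity, which starts with Maxwell's formula, converges for Poisson voids and for equilibrium hard spheres. The method is not limited to low density. In every dimension $d\ge2$, it shows that the conductivity and diffusivity of Bernoulli percolation are analytic in the whole supercritical phase. This answers a question of Gu and Zhao.

## 1. Introduction

### 1.1 Previous results

Maz'ya, Movchan and Nieves [1] approximate the solution of the mixed problem in a body with many small voids by a sum of interacting dipoles. They require the voids to be small compared with the *smallest* distance between them, and their error does not vanish at fixed volume fraction. Three questions underlie this subject.

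- Is there a convergent expansion for actual random dispersions, where voids come arbitrarily close?
- Does the density series for the effective conductivity, begun by Maxwell and continued by Jeffrey [2], converge?
- Is the conductivity analytic all the way to the percolation threshold?

The best results known to me are the following.

- Duerinckx and Gloria proved the first-order formula for general point processes [3]. They proved analyticity under random deletion of inclusions, assuming uniform ellipticity and a deterministic bound on the number of inclusions per unit cube [4]. For rigid particles they proved summability under random deletion or dilation, assuming uniform separation [5].
- For Poisson inclusions, even with uniformly elliptic coefficients, the known regularity is Gevrey of order 2 ([6], using an idea from [7]). This does not give a convergent series.
- For percolation, Kozlov [8] obtained the derivative at $p=1$ and asked about regularity at other $p$. Gu and Zhao [9] proved that the conductivity and diffusivity of bond percolation are $C^\infty$ on $(p_c,1]$. They left analyticity open [9, §1.2].

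### 1.2 Setting

Throughout, $d\ge2$ and $D\subset\mathbb R^d$ is bounded, open and convex. Let $m$ be Lebesgue measure. A *medium* is a Borel field $a$ of real symmetric matrices with $0\le a\le1$. Put $b=a^{1/2}$ and $H=L^2(D,m;\mathbb C^d)$. Let $\Pi$ be the orthogonal projection of $H$ onto
$$\mathcal X=\overline{\{b\nabla u:u\in C_c^\infty(D)\}}.$$
The *response operator* is $\mathsf A=b(1-\Pi)b$, so that
$$\langle g,\mathsf Ag\rangle=\inf_{u\in C_c^\infty(D)}\int_D|b(g+\nabla u)|^2\,dm .$$

Suppose $a$ is the indicator of the complement of a closed set $K$, and $g=\nabla v$. Then $\mathsf Ag$ is the gradient, extended by zero, of the variational solution of
$$\Delta u=0\text{ in }D\setminus K,\qquad u=v\text{ on }\partial D,\qquad\partial_nu=0\text{ on }\partial K .$$
For irregular $K$ we take this as the definition of the solution.

For a $\mathbb Z^d$-stationary random medium, the effective conductivity is the usual subadditive limit
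$$\xi\cdot\bar a\,\xi=\lim_{n\to\infty}n^{-d}\,\mathbb E\langle\xi,\mathsf A\xi\rangle,\qquad D=(0,n)^d. \tag{1}$$

To include bond percolation, we also allow $m$ to be length measure on the edges of $\mathbb Z^d$. Then $a$ is the projection onto the edge direction on open edges and is zero on closed edges. Formula (1) gives the standard network conductivity, as in [9].

### 1.3 Results

Consider a Poisson process of centres with intensity at most $\lambda$ at every point. Each centre $y$ independently carries a random compact void contained in $\overline B(y,\varepsilon)$. Its law is arbitrary and may depend on $y$. Let $\mathcal P$ be the finite family of voids centred within distance $\varepsilon$ of $D$.

Fix $g\in H$. For $F\subset\mathcal P$, let $J(F)$ be the field $\mathsf Ag$ when only the voids in $F$ are present. Then $J(\mathcal P)=\sum_nJ_n$, where
$$J_n=\sum_{F\subset\mathcal P,\ |F|=n}\ \sum_{F'\subset F}(-1)^{n-|F'|}J(F').$$
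The term $J_n$ involves only problems with at most $n$ voids.

**Theorem 1 (approximation to all orders, without separation).** There is $C_0=C_0(d)$ such that, if $q=C_0\lambda\varepsilon^d\le1/4$, then for all $n\geq 0$
$$\mathbb E\|J_n\|^2\le64\,q^n\|g\|^2,\qquad \mathbb E\Big\|J(\mathcal P)-\sum_{k\le n}J_k\Big\|^2\le256\,q^{n+1}\|g\|^2 .$$

Thus the voids need only be small compared with their *mean* spacing.

**Theorem 2 (Maxwell's series converges).**

1. For stationary Poisson voids as above, with intensity $\lambda$, we have $\bar a(\lambda)=\sum_n\bar a_n\lambda^n$ whenever $C_0\lambda\varepsilon^d<1$, with $|\bar a_n|\le8(C_0\varepsilon^d)^n$.
2. For non-overlapping spherical voids with the hard-sphere Gibbs distribution, $\bar a$ is a convergent power series in the volume fraction near zero.

Let $\lambda_c$ be the critical intensity for percolation of the union of Poisson unit balls. "Analytic on an interval" means having a holomorphic extension near each of its points, including an endpoint if it belongs to the interval.

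**Theorem 3 (analyticity beyond the dilute regime).** In every dimension $d\ge2$, the effective conductivity is analytic in the following cases.

- (a) Bond percolation, for $p\in(p_c,1]$. The diffusivity of the random walk on the infinite cluster is also analytic there.
- (b) Space with each unit lattice cube removed independently with probability $1-p$, for $p\in(p_c^{\rm site},1]$.
- (c) Space with Poisson unit balls removed, for $\lambda\in[0,\lambda_c)$.
- (d) The conductor formed by the union of Poisson unit balls, for $\lambda\in(\lambda_c,\infty)$.
- (e) Any uniformly elliptic stationary medium in which $a(y)$ is a fixed function of the Poisson points within distance 1 of $y$ and of an independent stationary background, for $\lambda\in[0,\infty)$.

Cases (a), (b), (d), and (c) in the plane, cover the whole supercritical phase of the conductor. Case (e) improves the Gevrey regularity of [6] to analyticity.

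In case (c) with $d\ge3$, the conductor is expected to persist beyond $\lambda_c$. We prove analyticity at every intensity where the standard local uniqueness property (LU) of Section 6 holds. We do not prove (LU) for this model when $\lambda\ge\lambda_c$.

### 1.4 Method

There are two ingredients. Section 2 writes $1-\Pi$ as the kernel projection of an operator whose spectral gap is uniform over all configurations, however large their defects. This uses the stable-decomposition idea of domain decomposition theory [10].

Section 3 implements a complex change of the probability law by a similarity transformation. Representing disorder on a tensor product goes back to Mookerjee [11], and transporting a state by a local generator resembles quasi-adiabatic continuation [12]. The obvious generator fails here, because it acts on a defect of size $n$ with strength that grows with $n$. We construct one whose action on that defect is exponentially small in $n$.

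**Notation.** From now on, distances between sites or sets are in the sup norm. Sites of $\mathbb Z^d$ at distance 1 are *adjacent*, and "connected" refers to this adjacency. For $X\subset\mathbb Z^d$, $X^k$ is its closed $k$-neighbourhood, and $x^k=\{x\}^k$. Given an integer $L\ge1$, put
$$Q_x=L(x+[0,1)^d),\qquad Q'_x=L(x+(-\tfrac12,\tfrac32)^d),\qquad Q(X)=\bigcup_{x\in X}Q_x .$$

## 2. A uniform spectral gap

This section is deterministic. Write
$$\mathcal E(u)=\int|b\nabla u|^2dm,\qquad \mathcal E_x(u)=\int_{Q(x^3)}|b\nabla u|^2dm .$$
A *cutoff for $x$* is a function $\eta\in C_c^\infty(Q'_x)$ with $0\le\eta\le1$ and $\eta=1$ near $\overline{Q_x}$. Call $x$ *active* if $Q'_x$ meets $D$.

A finite set $\mathcal B\subset\mathbb Z^d$ is *$(L,M)$-admissible* for $a$ if there are probability measures $\pi_y$ on the cubes $Q_y$ with the following properties, for every active $x\notin\mathcal B$ and every real $u\in C_c^\infty(D)$.

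- **(R1)** $|\pi_y(u)-\pi_x(u)|^2\le M\mathcal E_x(u)$ for all $y\in x^2$.
- **(R2)** For every $\delta>0$ there is a cutoff $\eta$ for $x$ with
$$\int|b\nabla\eta|^2dm\le M,\qquad\int|b\nabla\eta|^2(u-\pi_x(u))^2dm\le M\mathcal E_x(u)+\delta .$$

If $m$ is Lebesgue measure and $a$ is uniformly elliptic on $Q(x^3)$, both properties follow from Poincaré's inequality, with $\pi_y$ uniform.

Sites of $\mathcal B$ are *bad* and all others are *good*. The components of $\mathcal B$ are called *clusters*. No condition is imposed at bad sites.

Define the following operators on $H$.

- $\Gamma$ is the orthogonal projection onto the closure of $\nabla C_c^\infty(D)$. It does not depend on $a$.
- $P'_x$ is the orthogonal projection onto the closure of $b\nabla C_c^\infty(Q'_x\cap D)$. Put $P'=\sum_xP'_x$.
- For a cluster $Y$, $P_Y$ is the orthogonal projection onto the closure of $\{b\nabla v:v\in C_c^\infty(D),\ \operatorname{supp}\nabla v\subset Q(Y)\}$. The sum $P=\sum_YP_Y$ is an orthogonal projection.
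- $W$ is multiplication by $|Y|$ on $Q(Y)$ for each cluster $Y$, and by 1 elsewhere.

Set
$$B=\big(b(1-P)b+W^{-2}\big)^{1/2},\qquad G=(1-P)bB^{-1}.$$
Then $\|B\|\le2$ and $\|G\|\le1$. Both operators are block diagonal, with one block for each cluster and one for each good cube. On the block of a cluster $Y$ we have $\|B^{-1}\|\le|Y|$, and on a good cube $\|B^{-1}\|\le 1$.

Let $\Theta$ be the orthogonal projection onto $B\operatorname{ran}\Gamma$, and put
$$S=G\Theta G^*+P+P' . \tag{2}$$

**Proposition 4.** If $\mathcal B$ is $(L,M)$-admissible, then $S=0$ on $\mathcal X^\perp$ and $S\ge\kappa$ on $\mathcal X$, where $\kappa=\kappa(d,L,M)>0$.

**Proof.** The three terms of (2) are nonnegative and have range in $\mathcal X$. So only the lower bound needs proof. All the operators are real, and we may work with real functions. Fix $u\in C_c^\infty(D)$ and $\delta>0$. Implicit constants depend only on $d,L,M$.

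*Step 1: local means.* Call $x$ *grounded* if $Q'_x\not\subset D$. For good $x$, put $u_x=0$ if $x$ is grounded and $u_x=\pi_x(u)$ otherwise.

If $x$ is grounded, convexity gives a half-space that meets $Q'_x$ and is disjoint from $D$. It contains a cube $Q_y$ with $y\in x^2$, and $\pi_y(u)=0$. Hence (R1) gives $|u_x-\pi_x(u)|^2\le M\mathcal E_x(u)$ for every active good $x$. An inactive site and all its neighbours are grounded. Using (R1) again, we obtain
$$\sum_{x,y\text{ good, adjacent}}|u_x-u_y|^2\lesssim\mathcal E(u). \tag{3}$$

Let $\eta_x^0$ be the translates of a fixed cutoff. For active good $x$ choose $\eta_x$ by (R2), and for inactive good $x$ put $\eta_x=\eta^0_x$. If $N$ is the number of active sites, then
$$\int|b\nabla\eta_x|^2dm\lesssim1,\qquad\sum_{x\text{ good}}\int|b\nabla\eta_x|^2(u-u_x)^2dm\lesssim\mathcal E(u)+N\delta. \tag{4}$$

*Step 2: extending the increments.* For a cluster $Y$, the set $\partial Y=Y^1\setminus Y$ consists of good sites. In each component $U$ of $\partial Y$ choose a base point $x_U$, grounded if possible. Define $u^Y$ on $Y^1$ by $u^Y=0$ on $Y$ and $u_x^Y=u_x-u_{x_U}$ for $x\in U$. Then $u^Y$ vanishes at grounded sites.

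For adjacent $x,y$ put
$$\tau(x,y)=\begin{cases}u_y-u_x&\text{if both are good},\\ u^Y_y-u^Y_x&\text{if at least one lies in the cluster }Y.\end{cases}$$
On a triangle with a vertex in $Y$, all three values of $\tau$ are increments of $u^Y$. So $\tau$ sums to zero around every triangle. Triangles generate all cycles of our graph, and therefore $\tau(x,y)=w_y-w_x$ for some function $(w_x)$ on $\mathbb Z^d$.

The grounded set is connected. Indeed, it contains the complement of a large box, and by convexity one of the two rays in the directions $\pm e_1$ from a grounded site is entirely grounded. Since $\tau$ vanishes between grounded sites, we may normalise $w_x=0$ at all of them.

For an edge touching $Y$, Cauchy–Schwarz along a path in $\partial Y$ gives
$$|\tau|^2\lesssim|Y|\sum_{x,y\in\partial Y\text{ adjacent}}|u_x-u_y|^2.$$
There are $O(|Y|)$ such edges, and each site lies in boundedly many sets $\partial Y$. By (3),
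$$\sum_Y|Y|^{-2}\sum_{\text{edges touching }Y}|\tau|^2\lesssim\mathcal E(u). \tag{5}$$

*Step 3: decomposing $u$.* Order the sites so that good sites precede bad ones. Put
$$\chi_x=\eta_x^0\prod_{y<x}(1-\eta_y^0)\quad(\text{all }x),\qquad\tilde\chi_x=\eta_x\prod_{y<x}(1-\eta_y)\quad(x\text{ good}).$$
Then $\sum_x\chi_x=1$. On an open neighbourhood $\mathcal U$ of the closed good cubes, we have $\sum_{\rm good}\chi_x=\sum_{\rm good}\tilde\chi_x=1$. Define
$$w=\sum_x w_x\chi_x,\qquad\varphi_x=\tilde\chi_x\Big(u-u_x+\sum_{y\text{ good}}(u_x-u_y)\chi_y\Big)\quad(x\text{ good}),$$
and $v=u-w-\sum_x\varphi_x$.

Since $u_x$ and $w_x$ vanish at grounded sites, all these functions lie in $C_c^\infty(D)$. Also $\varphi_x\in C_c^\infty(Q'_x\cap D)$, and only $y\in x^1$ contribute to it.

On $Q_x$ we have $|\nabla w|\lesssim\max_{y\in x^1}|w_y-w_x|$. Also $|b\nabla\tilde\chi_x|\le\sum_{y\in x^1\text{ good}}|b\nabla\eta_y|$. Hence (3)–(5) give
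$$\|W^{-1}\nabla w\|^2+\sum_x\mathcal E(\varphi_x)\lesssim\mathcal E(u)+N\delta. \tag{6}$$

On $\mathcal U$ we have $v=\sum_{y\text{ good}}(u_y-w_y)\chi_y$. This is locally constant, because $u_y-w_y$ takes the same value at adjacent good sites. The closed sets $\overline{Q(Y)}$ are disjoint for different clusters. So each field $1_{Q(Y)}\nabla v$ is smooth, curl-free and compactly supported in $D\cap Q(Y)$. Its potential is constant outside the convex hull of its support, since $d\ge2$, and can be chosen in $C_c^\infty(D)$. Therefore $b\nabla v\in\operatorname{ran}P$.

*Step 4: the lower bound.* Put $h=b\nabla u-\sum_xb\nabla\varphi_x=b\nabla(w+v)$. By (6) and bounded overlap, $\|h\|^2\lesssim\mathcal E(u)+N\delta$. Step 3 gives $(1-P)h=(1-P)b\nabla w$. Consequently
$$b\nabla u=G\Theta(B\nabla w)+Ph+\sum_xP'_xb\nabla\varphi_x,$$
$$\|B\nabla w\|^2=\|(1-P)h\|^2+\|W^{-1}\nabla w\|^2\lesssim\mathcal E(u)+N\delta .$$
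Cauchy–Schwarz now yields $|\langle f,b\nabla u\rangle|^2\lesssim\langle f,Sf\rangle(\mathcal E(u)+N\delta)$ for every $f$. Let $\delta\to0$ and take the supremum over $u$ with $\mathcal E(u)\le1$. For $f\in\mathcal X$ this gives $\|f\|^2\lesssim\langle f,Sf\rangle$. ∎

## 3. Changing the law by a similarity transformation

Fix $r=5$. Let $\omega=(\omega_i)$ be finitely many variables, with values in standard $\sigma$-finite measure spaces $(\Omega_i,\mu_i)$. Put $\mu=\bigotimes\mu_i$.

Each variable has a *footprint* $F_i\subset\mathbb Z^d$, which is finite, nonempty and connected. A function of $\omega$ is *determined in $X$* if it depends only on the variables whose footprints meet $X$. We are given a set $\mathcal B(\omega)$ of bad sites, contained in a fixed finite set, such that $\{x\in\mathcal B\}$ is determined in $x^{r-1}$.

Write $(f,g)=\int fg$ for the **bilinear** pairing. Let $t\mapsto\psi_t^i\in L^2(\mu_i)$ be holomorphic on a disc $|t-t_0|<\rho_0$, with $(\psi^i_t,\psi^i_t)=1$ and $\psi^i_{t_0}$ real. Put
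$$\Psi_t=\bigotimes_i\psi_t^i,\qquad\mathbb E_t[T]=\int T(\omega)\Psi_t(\omega)^2\,d\mu .$$
Thus $\mathbb E_t$ is integration against a complex product measure. We regard a bounded random operator $T(\omega)$ on $H$ as a multiplication operator on $L^2(\mu)\otimes H$.

### 3.1 The generator

On the $i$-th tensor factor define
$$E_if=\psi^i_t\,(\psi^i_t,f),\qquad k_if=\dot\psi^i_t\,(\psi^i_t,f)-\psi^i_t\,(\dot\psi^i_t,f).$$
Since $(\dot\psi^i_t,\psi^i_t)=0$, we have $k_i\psi^i_t=\dot\psi^i_t$ and $E_ik_iE_i=0$. For the bilinear transpose, $E_i^T=E_i$ and $k_i^T=-k_i$.

Call a set *linked* if it is connected by steps of length at most $2r+1$. Let $\mathcal C_i(\omega)$ be the linked component containing $F_i$ of the set
$$F_i\cup(\mathcal B(\omega)\setminus F_i^r).$$
It does not depend on $\omega_i$. For a finite nonempty linked set $\gamma$, let $I_{i,\gamma}$ be the indicator of $\{\mathcal C_i=\gamma\}$. Define
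$$E_\gamma=\prod_{j:F_j\subset\gamma^r}E_j,\qquad K_\gamma=\sum_{i:F_i\subset\gamma}\big(k_iI_{i,\gamma}E_\gamma+E_\gamma I_{i,\gamma}k_i\big),\qquad K(t)=\sum_\gamma K_\gamma .$$
These sums are finite, and $K^T=-K$.

The indicator $I_{i,\gamma}$ commutes with $E_i$ and $k_i$, so $E_\gamma I_{i,\gamma}k_iE_\gamma=0$. Since $E_\gamma\Psi_t=\Psi_t$, it follows that
$$K(t)\Psi_t=\sum_i\sum_\gamma k_iI_{i,\gamma}\Psi_t=\sum_ik_i\Psi_t=\dot\Psi_t .$$

Solve $\dot U=KU$ with $U(t_0)=1$. Then $U(t)\Psi_{t_0}=\Psi_t$ and $U^{-1}=U^T$. Let $\alpha_t(T)=U(t)^{-1}TU(t)$. This is an algebra automorphism that fixes all deterministic operators on $H$. For $f,g\in H$,
$$\langle f,\mathbb E_t[T]g\rangle=\langle\Psi_{t_0}\otimes f,\ \alpha_t(T)\,\Psi_{t_0}\otimes g\rangle .$$
As $\Psi_{t_0}$ is a unit vector,
$$\|\mathbb E_t[T]\|\le\|\alpha_t(T)\|. \tag{7}$$

### 3.2 Its action on cluster operators

Put $Z_\gamma=\gamma^{3r+1}$. The number of linked sets of size $n$ with $0\in Z_\gamma$ is at most $C(d)^n$. We can therefore fix $\vartheta=\vartheta(d)>0$ such that
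$$\sum_{\gamma:\,0\in Z_\gamma}\vartheta^{|\gamma|}e^{3|Z_\gamma|}\le1. \tag{8}$$
Our probabilistic hypothesis is that, for some $A_0$, all $\gamma$ and all $|t-t_0|<\rho_0$,
$$\sum_{i:F_i\subset\gamma}\|k_i\|\,\|I_{i,\gamma}E_\gamma\|\le A_0\vartheta^{|\gamma|}. \tag{H}$$
Transposition preserves norms, so (H) implies $\|K_\gamma\|\le2A_0\vartheta^{|\gamma|}$.

A *cluster operator* is a finite sum $T(\omega)=\sum_YT_Y(\omega)$, indexed by nonempty connected sets $Y$, such that:

- $T_Y$ is determined in $Y^r$;
- $T_Y=1_{Q(Y^1)}T_Y1_{Q(Y^1)}$ and $\|T_Y\|\le2|Y|$;
- if $|Y|>1$, then $T_Y(\omega)=0$ unless $Y\subset\mathcal B(\omega)$.

The norm of $T$ may grow with the volume. The next bound does not.

**Proposition 5.** Assume (H). If $|t-t_0|<\min(\rho_0,1/(8A_0))$, every cluster operator satisfies
$$\|\alpha_t(T)-T\|\le16A_0|t-t_0|.$$

**Proof.** Call an operator *local in $Z$* if it lies in the algebra generated by multiplication operators determined in $Z$ and by operators on the tensor factors with $F_j\subset Z$. The operator $K_\gamma$ is local in $Z_\gamma$ and acts trivially on $H$. Checking on generators shows that it commutes with every operator local in a set disjoint from $Z_\gamma$.

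*Step 1: the first commutator.* We claim that
$$[T_Y,K_\gamma]=0\quad\text{unless }Y\subset\gamma^{2r}. \tag{9}$$
Let $\chi$ be the indicator that all sites at distance exactly $2r+1$ from $\gamma$ are good. By the definition of $\mathcal C_i$, we have $\chi I_{i,\gamma}=I_{i,\gamma}$. Also $\chi$ is determined in the complement of $\gamma^r$, so it commutes with $E_\gamma$ and with each $k_i$ occurring in $K_\gamma$. Thus $K_\gamma=\chi K_\gamma\chi$.

If $Y$ misses $\gamma^{2r}$, then $Y^r$ misses $\gamma^r$, and $T_Y$ commutes with every factor in $K_\gamma$. If $Y$ meets both $\gamma^{2r}$ and its complement, then $|Y|>1$ and $Y$ contains a site at distance $2r+1$ from $\gamma$. In that case $T_Y\chi=\chi T_Y=0$. This proves (9).

When $Y\subset\gamma^{2r}$, the commutator is local in $Z_\gamma$ and has norm at most $8A_0|Z_\gamma|\vartheta^{|\gamma|}$.

*Step 2: further commutators.* We use the classical counting argument for quantum spin systems [13, §6.2.1]. If $O$ is local in $Z$, then
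$$\big\|[\cdots[O,K(s_1)],\dots,K(s_n)]\big\|\le n!\,(4A_0)^ne^{|Z|}\|O\|. \tag{10}$$
To see this, expand each $K$. A sequence $\gamma_1,\dots,\gamma_n$ contributes only if each $Z_{\gamma_l}$ meets $Z\cup Z_{\gamma_1}\cup\dots\cup Z_{\gamma_{l-1}}$. Its contribution is at most $(4A_0)^n\|O\|\prod_l\vartheta^{|\gamma_l|}$.

Fix the sizes $z_l=|Z_{\gamma_l}|$ and put $N=|Z|+\sum_lz_l$. At each step there are at most $N$ choices of a contact point. Use $N^n\le n!\,e^N$, and then sum over the sets and their sizes by (8). This gives (10).

*Step 3: summation.* We have $\frac d{dt}\alpha_t(O)=\alpha_t([O,K(t)])$. Iterate this along the segment from $t_0$ to $t$. The resulting series converges because $K$ is bounded on the segment. Its $n$-th term integrates an $n$-fold commutator over a simplex of volume $|t-t_0|^n/n!$.

Apply Step 1 to the innermost commutator and (10) to the others. Since $4A_0|t-t_0|\le1/2$, the operator $\Delta_Y=\alpha_t(T_Y)-T_Y$ satisfies
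$$\|\Delta_Y\|\le16A_0|t-t_0|\sum_{\gamma:\,Y\subset\gamma^{2r}}|Z_\gamma|e^{|Z_\gamma|}\vartheta^{|\gamma|}.$$
Each $\gamma$ occurs for at most $2^{|Z_\gamma|}$ sets $Y$, and these satisfy $Y^1\subset Z_\gamma$. By (8),
$$\sup_y\sum_{Y:\,y\in Y^1}\|\Delta_Y\|\le16A_0|t-t_0|.$$

Finally, $\alpha_t$ fixes $1_{Q(Y^1)}$. So for $f,g\in L^2(\mu)\otimes H$,
$$\Big|\Big\langle f,\sum_Y\Delta_Yg\Big\rangle\Big|\le\sum_Y\|\Delta_Y\|\,\|1_{Q(Y^1)}f\|\,\|1_{Q(Y^1)}g\|\le16A_0|t-t_0|\,\|f\|\|g\|,$$
by Cauchy–Schwarz. ∎

## 4. The main estimate

**Proposition 6.** In the setting of Section 3, assume (H). Let $a(\omega)$ be a jointly measurable medium whose restriction to $Q_x$ is determined in $x^1$. Assume that $\mathcal B(\omega)$ is $(L,M)$-admissible for $a(\omega)$, for $\mu$-almost every $\omega$. Then there is $\rho\in(0,\rho_0)$, depending only on $d,L,M,A_0,\rho_0$, such that
$$\|\alpha_t(\mathsf A)\|\le8\qquad\text{for }|t-t_0|\le\rho .$$
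In particular, $\rho$ does not depend on $D$.

**Proof.** The projections of Section 2 are strongly measurable in $\omega$, by Gram–Schmidt applied to countable dense families of test functions. The event that $Y$ is a cluster is determined in $Y^r$. Hence $b,P,P',B,B^{-1},G,G^*$ are all cluster operators. By Proposition 5, $\alpha=\alpha_t$ changes each of them by at most $\delta=16A_0|t-t_0|$ in norm. Below, $\delta$ is small and the constants in $O(\delta)$ are absolute.

It remains to control $\Theta$. Put $R=\alpha(B)B^{-1}$ and $R'=B^{-1}\alpha(B)$. Then
$$R-1=\alpha(B)\big(B^{-1}-\alpha(B^{-1})\big),\qquad R'-1=\big(B^{-1}-\alpha(B^{-1})\big)\alpha(B).$$
Both are $O(\delta)$, however large $\|B^{-1}\|$ is.

Apply $\alpha$ to the identities
$$\Theta=B\Gamma(\Gamma B^2\Gamma+1-\Gamma)^{-1}\Gamma B,\qquad\Theta B\Gamma=B\Gamma,\qquad\Gamma B\Theta=\Gamma B.$$
Since $\alpha(\Gamma)=\Gamma$, the idempotent $\alpha(\Theta)$ has range $\alpha(B)\operatorname{ran}\Gamma=R\operatorname{ran}\Theta$ and kernel $\ker(\Gamma\alpha(B))=\ker(\Theta R')$. An idempotent is determined by its range and kernel, so
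$$\alpha(\Theta)=R\Theta(\Theta R'R\Theta+1-\Theta)^{-1}\Theta R'=\Theta+O(\delta).$$

By (2), $\|\alpha(S)-S\|=O(\delta)$. Choose $\rho$ so that this is at most $\kappa/4$ and $\delta\le1$.

By Proposition 4, the self-adjoint operator $S$ has spectrum in $\{0\}\cup[\kappa,\infty)$, and its kernel projection is $1-\Pi$. Hence
$$\alpha(1-\Pi)=\frac1{2\pi i}\oint_{|\zeta|=\kappa/2}(\zeta-\alpha(S))^{-1}d\zeta .$$
The integrand has norm at most $4/\kappa$, so $\|\alpha(1-\Pi)\|\le2$. Since $\|\alpha(b)\|\le2$, the claim follows. ∎

## 5. Dilute media: proofs of Theorems 1 and 2

Take $L=2$. Consider a standard Borel space of *objects*. Each object has a footprint, which is a nonempty connected subset of a fixed finite box in $\mathbb Z^d$. For a finite complex measure $\nu$ on the objects, with total mass $\nu(1)$, define the complex Poisson expectation
$$\mathbb E_\nu[f]=e^{-\nu(1)}\sum_{n\ge0}\frac1{n!}\int f(\{o_1,\dots,o_n\})\,d\nu^{\otimes n}.$$
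Let $\nu_j$ be the restriction of $\nu$ to objects with footprint $j$, and let $\|\nu_j\|$ be its total variation.

A *local rule* measurably assigns a medium to each finite configuration of objects. We require that the medium on $Q_x$ depend only on the objects whose footprints meet $x^1$, and that it be the identity if there are none.

**Proposition 7.** There is $\epsilon_0=\epsilon_0(d)>0$ with the following property. If $\|\nu_j\|\le\epsilon_0^{|j|}$ for every $j$, then the response operators of any two local rules satisfy
$$\|\mathbb E_\nu[\mathsf A]\|\le8,\qquad\|\mathbb E_\nu[\mathsf A\mathsf A']\|\le64 .$$

**Proof.** First suppose $\|\nu_j\|\le\epsilon^{|j|}$, where $\epsilon$ is small enough that $\sum_{j\ni0}\epsilon^{|j|/2}\le1$, the sum being over connected sets.

Let the variable $\omega_j$, with footprint $j$, be the configuration of objects having that footprint. Let $\mu_j$ be the Poisson law with intensity $|\nu_j|$. Choose a measurable $h$ with $h^2=d\nu_j/d|\nu_j|$, and set
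$$\psi_t^j(\omega_j)=e^{(\|\nu_j\|-t^2\nu_j(1))/2}\prod_{o\in\omega_j}t\,h(o),\qquad t_0=0,\quad\rho_0=1 .$$
Then $\psi_0^j$ is real, $(\psi^j_t,\psi_t^j)=1$, and $\mathbb E_t=\mathbb E_{t^2\nu}$. Direct computation gives
$$\|\psi_t^j\|^2\le e^{2\|\nu_j\|},\qquad\|\dot\psi_t^j\|\le C\|\nu_j\|^{1/2},\qquad\|k_j\|\le C\epsilon^{|j|/2}.$$
Let $\hat{\mathbb P}$ be the probability measure proportional to $|\Psi_t|^2\mu$. It is Poisson with intensity $|t|^2|\nu|$, so $\hat{\mathbb P}(\omega_j\ne\emptyset)\le\epsilon^{|j|}$.

Let $\mathcal B$ be the union of the sets $j^4$ with $\omega_j\ne\emptyset$. For good $x$, both media equal the identity on $Q(x^3)$. So $\mathcal B$ is admissible for both, with $M=M(d)$.

We verify (H). Suppose $\mathcal C_i=\gamma$, and let $y\in\gamma\setminus i$. Then $y\in j^4$ for some $j$ with $\omega_j\neq\emptyset$. We claim that $j\subset\gamma^r$.

Given $x\in j\setminus i^r$, follow a path in $j^4\subset\mathcal B$ from $x$ to $y$. Either it avoids $i^r$, or before entering $i^r$ it reaches a site at distance $r+1$ from $i$. In both cases $x\in\gamma$. This proves the claim.

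Since $|j^4|\le9^d|j|$, the event $\{\mathcal C_i=\gamma\}$ is contained in
$$\mathcal F=\Big\{\sum_{j\subset\gamma^r,\ \omega_j\ne\emptyset}|j|\ge9^{-d}(|\gamma|-|i|)\Big\}.$$
The exponential Markov inequality gives
$$\hat{\mathbb P}(\mathcal F)\le\epsilon^{9^{-d}(|\gamma|-|i|)/2}\prod_{j\subset\gamma^r}(1+\epsilon^{|j|/2})\le\epsilon^{9^{-d}(|\gamma|-|i|)/2}e^{|\gamma^r|}.$$
The event $\mathcal F$ involves only the factors on which $E_\gamma$ has rank one. Therefore
$$\|I_{i,\gamma}E_\gamma\|\le\|1_{\mathcal F}E_\gamma\|=\hat{\mathbb P}(\mathcal F)^{1/2}\prod_{j:F_j\subset\gamma^r}\|\psi_t^j\|^2. \tag{11}$$

The last product is at most $e^{2|\gamma^r|}$, and there are at most $2^{|\gamma|}$ choices of $i$. So the left side of (H) is at most $C(d)^{|\gamma|}\epsilon^{9^{-d}|\gamma|/4}$. For a small $\epsilon=\epsilon(d)$, (H) holds with $A_0=1$.

Proposition 6 now applies to both media, with the same automorphism and with $\rho=\rho(d)<1$. By (7) and multiplicativity of $\alpha_\rho$, both bounds hold for $\mathbb E_{\rho^2\nu}$. Take $\epsilon_0=\rho^2\epsilon$ and apply this to $\rho^{-2}\nu$. ∎

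**Proof of Theorem 1.** Rescale so that $\varepsilon=1$, and put $C_0=9\cdot2^d/\epsilon_0$. For $z\in\mathbb C$, the binomial formula gives
$$J^z:=\sum_nz^nJ_n=\sum_{F\subset\mathcal P}z^{|F|}(1-z)^{|\mathcal P\setminus F|}J(F).$$
Expand $\|J^z\|^2$ as a sum over pairs $F,F'$. Label each void according to whether it belongs to both sets, only the first, only the second, or neither. The four labels have weights
$$|z|^2,\quad\bar z(1-z),\quad(1-\bar z)z,\quad|1-z|^2,$$
which sum to 1. Hence
$$\mathbb E\|J^z\|^2=\langle g,\mathbb E_\nu[\mathsf A\mathsf A']g\rangle .$$
Here the objects are labelled voids, and $\nu$ is the intensity of $\mathcal P$ multiplied by the label weights. The two rules retain the voids of $F$ and of $F'$, respectively. A void centred in $Q_x$ has footprint $\{x\}$.

For $|z|=q^{-1/2}\geq 1$,
$$\|\nu_{\{x\}}\|\le2^d\lambda(|z|+|1-z|)^2\le9\cdot2^d\lambda/q=\epsilon_0 .$$
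Proposition 7 gives $\mathbb E\|J^z\|^2\le64\|g\|^2$. Averaging over this circle and using Parseval's identity yields
$$\sum_nq^{-n}\,\mathbb E\|J_n\|^2\le64\|g\|^2 .$$
This proves the first bound. The second follows from the triangle inequality and $q^{1/2}\le1/2$. ∎

**Proof of Theorem 2.** *Part 1.* The finite-volume quantities in (1) are entire functions of $\lambda$. By Proposition 7 and scaling, they are bounded by $8|\xi|^2$ on the disc $C_0|\lambda|\varepsilon^d\le1$. They converge for real $\lambda\ge0$. Vitali's theorem and Cauchy's estimates give the claim.

*Part 2.* Take balls of radius 1, with centres in a box $O$ and activity $z$. Let $Z_O(zh)$ be the partition function with position-dependent activity $zh(\cdot)$. We use the following classical facts about the Mayer expansion [14, Chapter 4]. For $|z|<z_0(d)$ and $|h|\le1$,
$$Z_O(zh)=\exp\sum_{n\ge1}\frac{z^n}{n!}\int_{O^n}\phi_n(y_1,\dots,y_n)\prod_kh(y_k)\,dy .$$
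The Ursell function $\phi_n$ vanishes unless the closed unit balls around the $y_k$ have connected union, and
$$\frac1{n!}\int|\phi_n(0,y_2,\dots,y_n)|\,dy_2\cdots dy_n\le C(d)^n.$$
For small $z\ge0$, the finite-volume Gibbs measures converge on bounded local functions, as $O\uparrow\mathbb R^d$, to the stationary Gibbs measure. Its density is analytic in $z$ and equals $z+O(z^2)$.

Take as objects the connected tuples $(y_1,\dots,y_n)$, with measure $\nu=\sum_n(z^n/n!)\,\phi_n\,dy$. The footprint of a tuple is the set of sites whose cubes contain its points. It is connected, and for small $|z|$
$$\|\nu_j\|\le\sum_{n\ge|j|}(C|z|)^n\le\epsilon_0^{|j|}.$$

Under $\mathbb E_\nu$, the union of all tuples has generating functional
$$\exp\int\Big(\prod_kh(y_k)-1\Big)d\nu=\frac{Z_O(zh)}{Z_O(z)}.$$
Generating functionals determine finite complex measures on configurations. So this union has the Gibbs law with complex activity $z$. (Such signed cluster representations appear in [15].)

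Removing the unit balls around all the points is a local rule. By Proposition 7, the Gibbs average of $\mathsf A$ has norm at most 8 on a complex disc that depends on neither $O$ nor $D$. It is holomorphic there because $Z_O(z)\ne0$.

Apply Vitali's theorem, first as $O\uparrow\mathbb R^d$ and then in (1). This shows that $\bar a$ is analytic in $z$ near 0. By the inverse function theorem, $z$ is analytic in the volume fraction. ∎

## 6. Proof of Theorem 3

### 6.1 Rare bad blocks suffice

Let $\omega_x$, with footprint $\{x\}$, consist of the random data in $Q_x$. Assign each edge to its lower endpoint and each unit cube to its lowest corner.

For Bernoulli variables, use counting measure. Let $\psi_t$ be the tensor product of one vector $(\cos t,\sin t)$ for each variable in the block, so that $p=\cos^2t$.

For Poisson points, use the Poisson law of intensity 1. Let $\psi_t=t^{N}e^{(1-t^2)L^d/2}$, where $N$ is the number of points in the block, so that $\lambda=t^2$.

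In both cases choose a real $t_0$ corresponding to the parameter of interest.

**Proposition 8.** There is $\beta=\beta(d)>0$ with the following property. Suppose that for some $L,M$ there are events $\mathcal G_x$, determined in $x^4$ and of probability at least $1-\beta$ at $t_0$. Suppose also that for every $D$, the set of active sites where $\mathcal G_x$ fails is $(L,M)$-admissible $\mu$-almost everywhere. Then $\bar a$ is analytic at the parameter corresponding to $t_0$.

**Proof.** Keep only the variables within distance $r$ of the active sites. Let $\hat{\mathbb P}$ again be the probability measure proportional to $|\Psi_t|^2\mu$. It is a product measure whose one-block law is continuous in $t$ in total variation. So we can choose $\rho_0$, independent of $D$, such that for $|t-t_0|<\rho_0$
$$\hat{\mathbb P}(\mathcal G_x^c)\le2\beta,\qquad\|\psi_t\|^{2(2r+1)^d}\le2 .$$

On $\{\mathcal C_i=\gamma\}$, all sites of $\gamma\setminus\{i\}$ are bad. We can select at least $(|\gamma|-1)/(4r+1)^d$ of them with disjoint $r$-neighbourhoods, and the corresponding events are independent. As in (11), the left side of (H) is at most
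$$\sup_t\|k_i\|\cdot|\gamma|\,2^{|\gamma|}(2\beta)^{(|\gamma|-1)/(2(4r+1)^d)}.$$
Choose $\beta$ with $4(2\beta)^{1/(2(4r+1)^d)}\le\vartheta$. Then (H) holds with $A_0$ independent of $D$.

By Proposition 6 and (7), $\|\mathbb E_t[\mathsf A]\|\le8$ on a disc independent of $D$. The image of the open disc under $\cos^2t$, or under $t^2$, is a complex neighbourhood of the parameter, by the open mapping theorem. This includes the endpoints $p=1$ and $\lambda=0$.

The quantities in (1) are entire in the parameter and uniformly bounded on this neighbourhood. Vitali's theorem completes the proof. ∎

In case (e), take $L=1$ and no bad sites. The bound $\|\mathbb E_t[\mathsf A]\|\le8$ did not use stationarity. It holds conditionally on the background, with uniform constants. Averaging over the background and applying Vitali's theorem proves (e).

### 6.2 From connectivity to admissibility

In cases (a)–(d), let $V$ be the conducting set. It is the union of the open edges in (a), and an open subset of $\mathbb R^d$ in (b)–(d). We use two properties.

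**(T)** Almost surely, for every open cube $Q$ with integer corners, $V\cap Q$ has finitely many components. Each has positive measure and satisfies a Poincaré inequality. Moreover, let $V_0$ be a finite union of bounded components of $V$. Then there are smooth functions $0\le\zeta_n\le1$, supported in any prescribed neighbourhood of $\overline{V_0}$, with
$$\int_V\big(|\zeta_n-1_{V_0}|^2+|b\nabla\zeta_n|^2\big)dm\to0 .$$

**(LU)** With probability tending to 1 as $L\to\infty$, both of the following hold. For each $y\in0^2$, the set $V\cap\operatorname{int}Q_y$ contains a *long* path, meaning one of diameter at least $L/10$. All long paths in $V\cap Q(0^2)$ lie in one component of $V\cap\operatorname{int}Q(0^3)$.

Property (T) holds at every parameter. It is immediate in (a).

In (c) and (d), the spheres and the integer coordinate hyperplanes almost surely meet transversally. So $V$ and $V\cap Q$ are locally Lipschitz, and distinct components have disjoint closures.

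In (b), the components of $V\cap Q$ are finite unions of cubes joined along faces. Distinct components of $V$ touch only on the $(d-2)$-skeleton of the lattice. Bounded parts of this skeleton have zero $H^1$-capacity, so cutting off near it produces the functions $\zeta_n$.

**Lemma 9.** If (LU) holds at a parameter, then the hypothesis of Proposition 8 holds there.

**Proof.** Fix $L$ so that the event in (LU) has probability at least $1-\beta/2$. On its translate to $x$, denote the distinguished component by $V_x$.

Let $\mathcal G_x$ require this translated event and two further conditions:

- the Poincaré constant of $V_x$ is at most $M'$;
- every component of $V\cap\operatorname{int}Q_y$, for $y\in x^2$, has measure at least $1/M'$.

The event $\mathcal G_x$ is determined in $x^4$. By (T), its probability is at least $1-\beta$ when $M'$ is large.

Let $\pi_y$ be the normalised restriction of $m$ to a component of $V\cap\operatorname{int}Q_y$ containing a long path. If there is none, choose $\pi_y$ arbitrarily. On $\mathcal G_x$, these components lie in $V_x$ for all $y\in x^2$. The Poincaré inequality on $V_x$ then gives (R1), as well as
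$$\int_{V_x}(u-\pi_x(u))^2dm\le C(d,L,M')\,\mathcal E_x(u). \tag{12}$$

For (R2), take a translate $\eta$ of a fixed cutoff that equals 1 within distance $L/5$ of $Q_x$ and vanishes beyond distance $3L/10$. Let $V_0$ be the union of the components of $V\cap\operatorname{int}Q(x^3)$, other than $V_x$, that meet $\operatorname{supp}\nabla\eta$.

Each such component stays within distance $L/10$ of this support, since otherwise it would contain a long path in $Q'_x$. So $V_0$ is a finite union of bounded components of $V$, and its closure misses $\overline{Q_x}$.

Take $\zeta_n$ from (T), vanishing near $\overline{Q_x}$. Then $\eta_n=\eta(1-\zeta_n)$ is a cutoff for $x$, and
$$b\nabla\eta_n\to1_{V_x}b\nabla\eta\quad\text{in }L^2(m).$$
Since $u$ is bounded, (12) gives (R2) for large $n$, with $M=M(d,L,M')$. ∎

### 6.3 Verification of (LU)

*Cases (a), (b), (d).* We use a standard consequence of the Grimmett–Marstrand theorem and its planar and continuum counterparts. Fix a supercritical parameter and $c>0$. With probability tending to 1 as $n\to\infty$, the configuration restricted to a box of side $n$ has a crossing cluster and no other cluster of diameter at least $cn$. See [16, §7.4] for bonds, and [17] for sites and Poisson balls.

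Apply this to a box slightly smaller than each $Q_y$, and to a box slightly larger than $Q(0^2)$. This gives (LU).

*Case (c).* For $\lambda<\lambda_c$, the diameter of a component of the union of balls has an exponential tail [18]. So, with probability tending to 1, the components $K_1,\dots,K_n$ meeting $\overline{Q(0^3)}$ all have diameter at most $L/100$.

We use the Phragmén–Brouwer property of the sphere $S^d$, $d\ge2$: if none of finitely many disjoint closed sets separates two given points, then their union does not separate them.

Apply it to the components of $\bigcup_lK_l\cup(S^d\setminus\operatorname{int}Q(0^3))$. The component containing $\infty$ misses $Q(0^2)$, so it does not separate points of that cube. No $K_l$ separates two long paths in $V$, because both leave a small box containing $K_l$. This proves the uniqueness part of (LU).

For existence, fill in the bounded complementary components of each $K_l$. The filled sets are nested or disjoint, and have diameter at most $L/100$. They therefore cannot cover a ball of radius $L/50$. So the central half of $Q_y$ contains two uncovered points at distance at least $L/10$. The same separation argument, with $Q_y$ in place of $Q(0^3)$, joins them in $V\cap\operatorname{int}Q_y$. Thus (LU) holds.

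In the plane, $\lambda_c$ is also the percolation threshold of the complement of the discs [18]. So (c) covers the whole supercritical phase of the conductor when $d=2$.

Lemma 9 and Proposition 8 now give analyticity of $\bar a$ in cases (a)–(d).

Finally, in case (a) the diffusivity of the variable-speed walk satisfies $\sigma^2(p)\,\mathrm{Id}=2\bar a(p)/\theta(p)$, where $\theta$ is the percolation probability. Both $\sigma$ and $\theta$ are positive on $(p_c,1]$; see [9, §1]. Georgakopoulos and Panagiotis [19] proved that $\theta$ is analytic on $(p_c,1]$. Hence so is $\sigma$. This completes the proof of Theorem 3. ∎
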